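\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\ntr}{\overline{\mathrm{tr}}\,}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\pf}[1]{\medskip\noindent\textbf{Proof of #1:}}

\begin{document}
\title{Random Permutations and Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a bounded number of independent, uniformly random permutations of $n$ points define an expander Cayley graph of $\Alt(n)$ or $\Sym(n)$ with probability tending to $1$. We also show that for all large $n$ both groups have expander Cayley graphs of degree $3$, the smallest possible degree.
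\end{abstract}

One says that a finite graph is an $\epsilon$-expander if every set $A$ containing at most half of the vertices has at least $\epsilon|A|$ neighbours outside $A$. Almost all regular graphs of a fixed degree $\geq3$ are expanders. For the Cayley graphs of a given family of groups it is much harder to decide whether expanders exist, and whether they are typical; the survey~\cite{Lu} describes both problems. We will measure expansion through representations.

\begin{definition}
The \emph{Laplacian} of a tuple $g=(g_1,\dots,g_d)$ of elements of a finite group $G$ is
$$
\Delta_g=\sum_{i=1}^d(1-g_i)^*(1-g_i).
$$
The tuple has \emph{gap} $\epsilon$ in a unitary representation if $\langle\Delta_gv,v\rangle\geq\epsilon\|v\|^2$ for all $v$ orthogonal to the $G$-invariant vectors. It is \emph{$\epsilon$-expanding} if it has gap $\epsilon$ in every unitary representation of $G$.
\end{definition}

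An $\epsilon$-expanding tuple generates $G$, its Kazhdan constant is at least $\sqrt{\epsilon/d}$, and its Cayley graph is an $(\epsilon/4d)$-expander.

\medskip

For the symmetric and alternating groups the existence problem was solved by M.~Kassabov.

\begin{theorem}[\cite{K1,K2}]
\label{kas}
For suitable constants $L$ and $\epsilon>0$, all the groups $\Alt(n)$ and $\Sym(n)$ have explicit $\epsilon$-expanding tuples of length at most $L$.
\end{theorem}

These tuples are very special: they come from copies of a power of $\mathrm{SL}_{3s}(\mathbb{F}_2)$ acting along the axes of a cube. Later P.-E.~Caprace and Kassabov~\cite{CK} used tame automorphism groups to find expanding pairs in $\Alt(p^7-1)$, $p$ prime. The question whether every $\Alt(n)$ has an expanding pair is raised in~\cite{BGGT}.

\medskip

Much less has been known about typical tuples. By the theorem of N.~Alon and Y.~Roichman~\cite{AR}, $O(\log|G|)$ random elements of any finite group $G$ give an expander. For $\Sym(n)$ this is $O(n\log n)$ elements, and the problem of what happens for boundedly many is posed in~\cite{K1}. In simple groups of Lie type of bounded rank two random elements suffice~\cite{BG,BGGT}, and one expects the same for permutations (see \cite[Problem~2.28]{Lu} and~\cite{Je}):

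\begin{conjecture}
\label{conj}
There is $\epsilon>0$ such that a random pair of elements of $\Alt(n)$ is $\epsilon$-expanding with probability tending to $1$.
\end{conjecture}

The statement with the pair replaced by a tuple of any fixed length is also recorded as open in~\cite{BGGT,Ca}. The closest results are of two kinds. Friedman, Joux, Roichman, Stern and Tillich~\cite{FJRST} proved that two random permutations have a gap in the action on $k$-tuples of points for fixed $k$, and E.~Cassidy~\cite{Ca} obtained a nearly optimal gap for $k\leq n^\alpha$, $\alpha<1/20$. The Cayley graph is the case $k=n$. For the Cayley graph itself, Helfgott, Seress and \.Zuk~\cite{HSZ} proved a gap of at least $n^{-3}(\log n)^{-O(1)}$.

\medskip

Our main result is that the expansion in Theorem~\ref{kas} holds for almost every tuple of a suitable fixed length.

\begin{theorem}
\label{main}
There are absolute constants $d$ and $\epsilon>0$ with the following property. Let $g_1,\dots,g_d$ be independent uniformly random elements of $\Sym(n)$, or of $\Alt(n)$. With probability tending to $1$ as $n\to\infty$, they generate $\Alt(n)$ or $\Sym(n)$ and form an $\epsilon$-expanding tuple in this group.
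\end{theorem}

We do not prove Conjecture~\ref{conj}: our $d$ is a large constant, which we have not computed. If one is allowed to choose the generators, then their number can be made optimal.

\begin{theorem}
\label{cubic}
There is $\epsilon>0$ such that, for all large $n$, each of $\Alt(n)$ and $\Sym(n)$ has an $\epsilon$-expanding pair $(x,y)$ in which $y$ is an involution. In particular both groups have $3$-regular Cayley graphs forming a family of expanders.
\end{theorem}

\medskip

Theorem~\ref{main} implies that the Cayley graph defined by $d$ random permutations has diameter $O(n\log n)$, and that the lazy random walk on it mixes in $O(n\log n)$ steps. Both bounds are sharp up to a constant factor. The bounds in~\cite{HSZ}, which hold already for two generators, are $n^2(\log n)^{O(1)}$ and $n^3(\log n)^{O(1)}$. The proof of Theorem~\ref{main} does not use Theorem~\ref{kas} or the results of~\cite{Ca}.

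\bigskip

\noindent
\textbf{Proof of Theorem~\ref{main}:}
We will count the small eigenvalues of $\Delta_g$ before trying to exclude them. The aim is to show, for all $K\leq n/2$, that in the action on $K$-tuples they form a proportion at most $n^{-\delta K}$ of all eigenvalues. Character bounds turn this into a proportion $D^{-\delta}$ in each irreducible representation of dimension $D$, and a bounded number of independent tuples then removes the small eigenvalues altogether (Proposition~\ref{end}).

If there are many small eigenvalues, then two random words often send a $K$-tuple to the same place, even after we impose many restrictions on the words (Lemma~\ref{collide}). We will use two arguments to show that such collisions are rare. The first exposes a new random generator $c$ one value at a time (Proposition~\ref{amplify}). It is enough for small $K$, but for large $K$ it runs out of unexposed values. The second compares $c$ with $c\tau$, where $\tau$ has small support, and shows that these cannot both give many small eigenvalues (Proposition~\ref{twocopy}).

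\medskip

From now on $G=\Sym(n)$, $n$ is large, and constants do not depend on $n$. ``Almost surely'' means with probability tending to $1$. Let $X_K$ be the set of ordered $K$-tuples of distinct points, so $|X_K|=(n)_K=n(n-1)\cdots(n-K+1)$. We identify a $G$-set with its permutation representation. A gap on $X_K$ implies the same gap on $X_k$ for $k\leq K$. We quote three results.

\begin{itemize}
\item[(A)] \cite[Theorem 2.1]{FJRST} There is $\epsilon_0>0$ such that two random permutations almost surely have gap $\epsilon_0$ on $X_2$.
\item[(B)] \cite[Theorems 1.1 and 1.3]{LaS} Let $\eta>0$ and let $n$ be large in terms of $\eta$. If $\chi$ is an irreducible character of $G$, $u\in G$ and $f=\max(\fix(u),1)$, then
$$
|\chi(u)|\leq\chi(1)^{\frac12+\frac{\log f}{2\log n}+\eta}.
$$
\item[(C)] \cite[Theorem 1.1]{LiS} For fixed $t>0$, the sum of $\chi(1)^{-t}$ over the irreducible characters of $G$ with $\chi(1)>1$ tends to $0$.
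\end{itemize}

For a $d$-tuple $g$, the element $\mu_g=1-\Delta_g/4d$ is a symmetric probability measure on $G$ with spectrum in $[0,1]$. Let $N(\rho;g,\epsilon)$ be the proportion of the eigenvalues of $\rho(\Delta_g)$ that are at most $\epsilon$, and put $N_K(g,\epsilon)=N(X_K;g,\epsilon)$. Appending elements to $g$ increases $\Delta_g$, so it preserves gaps and upper bounds on $N$. If $\ntr$ is the trace divided by the dimension, then
\begin{equation}
\label{trace}
N(\rho;g,\epsilon)\left(1-\tfrac{\epsilon}{4d}\right)^\ell\leq\ntr\rho(\mu_g^\ell)\leq N(\rho;g,\epsilon)+\left(1-\tfrac{\epsilon}{4d}\right)^\ell .
\end{equation}
For $\rho=X_K$ the middle term is the mean of $(\fix(u))_K/(n)_K$, where $u$ has law $\mu_g^\ell$.

We say that a function $h(K)$ is \emph{attained} on an interval $I$ (both depending on $n$) if there are constants $d$ and $\epsilon,\delta\in(0,1)$ such that a random $d$-tuple $g$ almost surely satisfies
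$$
N_K(g,\epsilon)\leq e^{-\delta h(K)}\qquad\mbox{for all powers of two }K\in I.
$$

\medskip

In the next four statements we fix constants $d$ and $\epsilon_0\in(0,1)$, and a $d$-tuple $g$. Put $\gamma=10^{-3}$ and
$$
\omega=\mu_g^T,\qquad T=2b\left\lfloor\tfrac13\gamma\log n\right\rfloor,
$$
where the integer $b=b(d,\epsilon_0)$ is so large that $(1-\epsilon_0/4d)^T\leq n^{-10}$. If $g$ has gap $\epsilon_0$ on $X_k$, then for $\xi,\xi'\in X_k$ and $r\geq1$,
\begin{equation}
\label{mix}
\left|\omega^r\{u:u\xi=\xi'\}-1/(n)_k\right|\leq n^{-10r}.
\end{equation}

\begin{lemma}
\label{cheb}
Let $k\in\{1,2\}$ and let $g$ have gap $\epsilon_0$ on $X_{2k}$. Let $\xi_1,\dots,\xi_m\in X_k$ have pairwise disjoint sets of entries, let $U\subset X_k$, and put $\lambda=m|U|/|X_k|$. If $v$ has law $\omega$ and $Y=\#\{i:v\xi_i\in U\}$, then
$$
\Prob(|Y-\lambda|\geq t)\leq(6\lambda+n^{-4})/t^2 .
$$
\end{lemma}

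\pf{Lemma~\ref{cheb}}
For uniform $v$ we have $\E Y=\lambda\leq n$ and
$$
\E Y(Y-1)\leq m^2|U|^2/(n)_{2k}\leq(1+5/n)\lambda^2,
$$
so $\E(Y-\lambda)^2\leq6\lambda$. This expectation is a sum of $m^2$ terms, each involving the images of at most four points. By~(\ref{mix}), each term changes by at most $n^{-6}$ when we pass to $\omega$. Now apply Chebyshev's inequality. $\square$

\medskip

Given positive integers $r$ and $s$, we consider the random words
$$
w=c^{\theta_s}a_s\cdots c^{\theta_1}a_1,\qquad w'=c^{\theta_s}a'_s\cdots c^{\theta_1}a'_1
$$
in a letter $c$. The \emph{blocks} $a_t,a'_t$ have law $\omega^r$, the signs $\theta_t=\pm1$ are uniform, and all of them are independent. The two words share their signs. We refer to $c^{\theta_t}a_t$ as \emph{round} $t$.

A \emph{steering rule} assigns to each history $(a_1,\theta_1,\dots,a_{t-1},\theta_{t-1})$ a set of \emph{allowed} values of $a_t$, in such a way that
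\begin{equation}
\label{steer}
\omega\{v: vu\mbox{ is not allowed}\}\leq\tfrac12n^{-\gamma}\qquad\mbox{for every }u\in G.
\end{equation}
A word is allowed if each of its blocks is allowed, given the history of that word.

\begin{lemma}
\label{collide}
There is $\epsilon=\epsilon(d,\epsilon_0)>0$ with the following property. Let $X$ be a finite $G$-set, let $c$ be any permutation of $X$, and suppose that $N(X;(g,c),\epsilon)\geq e^{-H}$ with $H\geq1$. Let a steering rule be given for each $x\in X$. Then, for uniformly random $x\in X$,
$$
\Prob\left(w\mbox{ and }w'\mbox{ are allowed, and }wx=w'x\right)\geq e^{-13H}(4n^{\gamma r})^{-2s}.
$$
\end{lemma}

\pf{Lemma~\ref{collide}}
We first find many small almost invariant sets. This is a local Cheeger argument of a familiar kind; compare~\cite{ABS}. Write $\Delta=\Delta_{(g,c)}$ and put
$$
P=1-\frac{\Delta}{4d+4},\qquad \epsilon'=\frac{\epsilon}{4d+4},\qquad \ell=\left\lfloor\frac H{4\epsilon'}\right\rfloor\geq\frac H{8\epsilon'} .
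$$
By~(\ref{trace}), $\ntr P^{2\ell}\geq e^{-2H}$. So for at least $e^{-3H}|X|$ points $x_0$ the function $f=P^\ell\delta_{x_0}$ satisfies $\|f\|^2\geq e^{-3H}$. For such a point, Jensen's inequality for the spectral measure of $\delta_{x_0}$ gives
$$
\langle Pf,f\rangle\geq\|f\|^{2+1/\ell}\geq(1-12\epsilon')\|f\|^2,
$$
that is, $\langle\Delta f,f\rangle\leq12\epsilon\|f\|^2$.

Put $f_1=\max(f-\|f\|^2/4,0)$. Since $\sum f=1$, we have $\|f_1\|^2\geq\|f\|^2/2$, and hence $\langle\Delta f_1,f_1\rangle\leq24\epsilon\|f_1\|^2$. By the Cauchy--Schwarz inequality, each of the $d+1$ generators moves $f_1^2$ by at most $10\sqrt\epsilon\,\|f_1^2\|_1$ in the $\ell^1$ norm. Therefore some nonempty level set $A$ of $f_1^2$ satisfies
$$
|\sigma A\,\triangle\,A|\leq\beta|A|\quad\mbox{for all }\sigma\in\{g_1,\dots,g_d,c\},\qquad\beta=10(d+1)\sqrt\epsilon .
$$
We choose $\epsilon$ so that $(b+1)\beta\leq1/10$. On $A$ we have $f\geq e^{-5H}$. As $P$ is doubly stochastic, $|A|\leq e^{5H}$, and a given point lies in $A$ for at most $e^{5H}$ choices of $x_0$.

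\medskip

Next we find a nonempty $B\subset A$ such that every $x\in B$ satisfies
$$
\mbox{(i) }\ \mu_g^{2b}\{u:ux\in B\}\geq1/20,\qquad\mbox{(ii) }\ cx\in B\ \mbox{ or }\ c^{-1}x\in B.
$$
Starting with $B=A$, delete points violating (i) or (ii), one at a time. Suppose that all of $A$ is deleted. Let $V_2$ consist of the points that violated (ii) when they were deleted, and let $V_1=A\setminus V_2$. The sets $V_2$ and $cV_2$ are disjoint and lie in $A\cup cA$, so $|V_1|\geq(1-\beta)|A|/2$. Counting each pair of points of $V_1$ at the moment when the first of them is deleted, we get
$$
\|\mu_g^b1_{V_1}\|^2=\langle\mu_g^{2b}1_{V_1},1_{V_1}\rangle\leq2|V_1|/20\leq0.1|A|.
$$
But $\langle\mu_g^b1_{V_1},1_A\rangle\geq|V_1|-b\beta|A|\geq0.4|A|$, which gives $\|\mu_g^b1_{V_1}\|^2\geq0.16|A|$. This contradiction shows that $B$ exists. The union of the sets $B$ over all $x_0$ has at least $e^{-8H}|X|$ points.

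\medskip

By (i), $\omega\{u:uy\in B\}\geq n^{-\gamma}$ for all $y\in B$. Write a block as $vu$, where $u$ has law $\omega^{r-1}$ and $v$ has law $\omega$. By~(\ref{steer}) and (ii), a round that starts in $B$ has an allowed block and ends in $B$ with probability at least $n^{-\gamma r}/4$. Thus for $x\in B$,
$$
\Prob(w\mbox{ is allowed and }wx\in B)\geq(4n^{\gamma r})^{-s}.
$$
Given the signs, $w$ and $w'$ are independent and identically distributed. By the Cauchy--Schwarz inequality, the event in the lemma has probability at least $(4n^{\gamma r})^{-2s}/|B|$ for this $x$. It remains to average over $x$. $\square$

\medskip

In the next two propositions $\epsilon$ is the constant from Lemma~\ref{collide}. The first one multiplies the exponent in a bound for $N$ by $s$, at the cost of one more generator. Its exposure argument is in the spirit of Broder and Shamir~\cite{BS}.

\begin{proposition}
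\label{amplify}
Suppose that $g$ has gap $\epsilon_0$ on $X_2$, that $8$ divides $K$, and that $N_{K/4}(g,\epsilon_0)\leq e^{-h}$ with $h\geq\frac12\log n$. Let $s$ be an integer such that
$$
2\leq s\leq n^{1/4},\qquad100Ks^2\leq n,\qquad100K\leq hs\leq K\log n.
$$
Then a uniformly random $c\in G$ satisfies $N_K((g,c),\epsilon)\leq e^{-hs/1000}$ with probability at least $1-e^{-hs/50}$.
\end{proposition}

\pf{Proposition~\ref{amplify}}
Take $r=\lceil h/\log n\rceil\leq2h/\log n$. We view $x\in X_K$ as a list of $K$ particles. Under $w$, the particle starting at $q_0$ visits the points
$$
p_t=a_tq_{t-1},\qquad q_t=c^{\theta_t}p_t\qquad(1\leq t\leq s).
$$
An \emph{edge} is a pair $(z,cz)$. In round $t$ the particle uses the edge $E_t$, equal to $(p_t,q_t)$ if $\theta_t=1$ and to $(q_t,p_t)$ if $\theta_t=-1$. Primed letters refer to $w'$.

Let $R_t$ be the set of all endpoints of edges used by any particle before round $t$, so $|R_t|\leq2Ks$. We allow $a_t$ if at most $K/(10s)$ particles have $p_t\in R_t$. In Lemma~\ref{cheb} we then have $\lambda\leq2K^2s/n\leq K/(50s)$, so the left side of~(\ref{steer}) is $O(s^3/n)$. Hence this is a steering rule.

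Let $\Phi(c)$ be the probability in Lemma~\ref{collide} for $X=X_K$. If $c$ violates the conclusion of the proposition, then
$$
\Phi(c)\geq e^{-0.013hs}(4n^{\gamma r})^{-2s}\geq e^{-0.018hs}.
$$
By Markov's inequality it is enough to prove that
\begin{equation}
\label{phi}
\E_c\Phi(c)\leq2e^{-hs/20}.
\end{equation}

Fix $x$, the signs and the blocks, and consider a $c$ for which both words are allowed and $wx=w'x$. Call a particle \emph{clean} if $p_t\notin R_t$ and $p'_t\notin R'_t$ for all $t$. At least $0.8K$ particles are clean. The edges $E_t$, over all clean particles and all $t$, are pairwise distinct, and so are the edges $E'_t$. Call a particle \emph{split} if $p_t\neq p'_t$ for some $t$. Either $K/4$ clean particles are not split, or more than $K/2$ clean particles are split.

\medskip

For the first case, fix a set of $K/4$ particles in one of at most $2^K$ ways, and expose their edges $E_t$ in order of time. As long as their points $p_t$ avoid the exposed edges, their points $q_t$ form a uniform tuple of distinct points in a set of size at least $n-Ks$. If the particles are not split and $t<s$, then all these points are fixed by $a_{t+1}^{-1}a'_{t+1}$. If this permutation has $f$ fixed points, the conditional probability is at most
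$$
\frac{(f)_{K/4}}{(n-Ks)_{K/4}}\leq e^{K/s}\frac{(f)_{K/4}}{(n)_{K/4}}.
$$
The permutations $a_{t+1}^{-1}a'_{t+1}$ are independent with law $\omega^{2r}$. By~(\ref{trace}) the last fraction has mean at most $e^{-h}+n^{-20r}\leq2e^{-h}$. So the first case contributes to~(\ref{phi}) at most
$$
2^Ke^K(2e^{-h})^{s-1}\leq e^{-hs/20}.
$$

\medskip

For the second case, consider a clean split particle and let $t$ be the first time with $p_t\neq p'_t$. Then $E_t\neq E'_t$, while $E_i=E'_i$ for $i<t$. The point $p_t$ is computed from these earlier edges. We claim that one edge of the particle can be predicted from its other edges. There are three possibilities.
\begin{itemize}
\item $E_t$ is none of $E'_1,\dots,E'_s$. Follow $w'$ to its end $q'_s=q_s$, and then follow $w$ backwards to $q_t$. This predicts $E_t$.
\item $E_t=E'_{t'}$ with $t'>t$ and $\theta_{t'}=-\theta_t$. Then $q'_{t'}=p_t$, so following $w'$ up to $p'_{t'}$ predicts $E'_{t'}$.
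\item $E_t=E'_{t'}$ with $t'>t$ and $\theta_{t'}=\theta_t$. Then $q'_{t'-1}=(a'_{t'})^{-1}p_t$, so following $w'$ up to $p'_{t'-1}$ predicts $E'_{t'-1}$.
\end{itemize}
In each case the predicted edge is not used in the computation. The procedure is specified by $t$ or by $(t,t')$, so there are at most $s^2$ procedures.

The predicted edge of a particle is used by at most one other clean particle. A directed graph with out-degrees at most $1$ is $3$-colourable. Hence we can choose $K/8$ clean split particles, none of which uses the predicted edge of another.

Now fix a set of $K/8$ particles and a procedure for each of them, and run these procedures on a random $c$. They expose at most $Ks/4$ edges. Given these edges, $K/8$ distinct unexposed predictions are all correct with probability at most $1/(n-Ks)_{K/8}\leq(2/n)^{K/8}$. So the second case contributes at most
$$
2^K(2s^2/n)^{K/8}\leq n^{-K/20}\leq e^{-hs/20}.
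$$
This proves~(\ref{phi}). $\square$

\medskip

The next proposition provides a starting bound for large $K$. In its proof no values of $c$ are exposed, and the randomness comes from the words. Conjugating a permutation of small support by random words is a device of~\cite{BBS,HSZ}. Tuples differing by such a permutation are compared in~\cite{Je}, in order to bound a gap from above.

\begin{proposition}
\label{twocopy}
Suppose that $g$ has gap $\epsilon_0$ on $X_k$ for $k=\lfloor n^{1/5}\rfloor$. For $n^{1/5}\leq K\leq n/2$ put
$$
\varphi_K=\min(n/K,\log n),\qquad h=K\log n/\varphi_K .
$$
Then a uniformly random $c\in G$ satisfies $N_K((g,c),\epsilon/4)\leq e^{-h/10^5}$ with probability at least $1-n^{-1/20}$.
\end{proposition}

\pf{Proposition~\ref{twocopy}}
Call $c$ \emph{bad} if it violates the inequality. Put
$$
j=n/K,\qquad r=\lfloor n^{1/10}\rfloor,\qquad m=2\lceil10rj\varphi_K\rceil,\qquad s=\left\lfloor\frac n{16m}\right\rfloor .
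$$
Then $m=O(n^{9/10}\log n)$ and
\begin{equation}
\label{scale}
h/400\leq rs\log n\leq h/320 .
\end{equation}
We will show that \emph{$c$ and $c\tau$ are never both bad if $\tau$ is a product of $m$ disjoint transpositions}. This suffices. Indeed, take $\lfloor n/m\rfloor$ involutions $\pi_i$ with disjoint supports of size $m$. For every $c$ at most one of the elements $c\pi_i$ is bad, so the proportion of bad elements is at most $1/\lfloor n/m\rfloor\leq n^{-1/20}$.

Suppose that $c$ and $c\tau$ are both bad. Let $G$ act diagonally on $X=X_K\times X_K$, and let the extra letter act by $(c,c\tau)$. For unitary operators $U_1,U_2$ we have
$$
\|(U_1\otimes U_2-1)v\|\leq\|(U_1\otimes1-1)v\|+\|(1\otimes U_2-1)v\| .
$$
So the Laplacian on $X$ is at most $2(\Delta_{(g,c)}\otimes1+1\otimes\Delta_{(g,c\tau)})$, and Lemma~\ref{collide} applies with $H=2h/10^5$. By~(\ref{scale}), for any steering rules,
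\begin{equation}
\label{lower}
\Prob(\mbox{both words are allowed and agree at }x)\geq e^{-h/3000}.
\end{equation}

Let $w_t\in G$ be the product of the first $t$ rounds of $w$, and let $\tilde w_t$ be the same product with $c\tau$ in place of $c$. Put $y_t=w_t^{-1}\tilde w_t$. Then
$$
y_t=\sigma_ty_{t-1},\qquad\sigma_t=(a_tw_{t-1})^{-1}\tau_{\theta_t}(a_tw_{t-1}),
$$
where $\tau_1=\tau$ and $\tau_{-1}=c\tau c^{-1}$.

Write $x=(z,\tilde z)$. If $j<\log n$, let $Z$ and $\tilde Z$ be the sets of entries of $z$ and $\tilde z$. If $j\geq\log n$, let both be the set of all $n$ points. In either case $|Z|=|\tilde Z|=\zeta n$ with $\zeta\geq1/\log n$, and
$$
M=\lfloor m\zeta^2/2\rfloor\geq\max(10r,\ m\zeta^2/3).
$$
Say that round $t$ \emph{creates} the pair $(p,q)\in\tilde Z\times Z$ if $y_tp=q\neq y_{t-1}p$. We \emph{mark} the first $M$ pairs that it creates in a fixed ordering, or all of them if there are fewer. We allow $a_t$ if, for both values of $\theta_t$,
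\begin{itemize}
\item round $t$ creates at least $M$ pairs, and
\item $\sigma_t$ moves at most $M/4$ points that are second coordinates of previously marked pairs.
\end{itemize}

To check~(\ref{steer}), write $a_t=vu$ and note that $v^{-1}$ also has law $\omega$. List the transpositions of $\tau_{\theta_t}$ as $\xi_1,\dots,\xi_m\in X_2$. Each $i$ with $v^{-1}\xi_i\in uw_{t-1}(Z\times y_{t-1}\tilde Z)$ creates a different pair, and for this count Lemma~\ref{cheb} has $\lambda\geq(2-o(1))M$. For the second condition, apply the lemma to the $2m$ points moved by $\tau_{\theta_t}$, where $\lambda\leq2m\cdot Ms/n\leq M/8$. So the conditions fail with probability $O(1/M)=O(n^{-1/10})$, and we have a steering rule.

A pair $(p,q)$ marked in round $t$ remains in the graph of $y_t,y_{t+1},\dots$ until $q$ is moved again. At any time the remaining marked pairs have distinct second coordinates. So if $w$ is allowed, then each round removes at most $M/4$ of them, and at least $3Ms/4$ distinct marked pairs \emph{survive} in the graph of $y_s$.

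\medskip

Let $y^*$ be the permutation $y_s$ formed from the other word $w'$. Let $F$ be the set of points on which $w_s$ and $w'_s$ agree, and let $\tilde F$ be the set on which $\tilde w_s$ and $\tilde w'_s$ agree. If $y_sp=q$ with $p\in\tilde F$ and $q\in F$, then also $y^*p=q$. We claim that, outside an event of probability at most $e^{-h/300}$, the event in~(\ref{lower}) implies:
\begin{equation}
\label{many}
\mbox{at least $Ms/2$ marked pairs of $w$ lie in the graph of $y^*$.}
\end{equation}
If $j<\log n$, then agreement at $x$ means that $Z\subset F$ and $\tilde Z\subset\tilde F$, so all surviving pairs lie in the graph of $y^*$. Let $j\geq\log n$, so that $h=K$. If $F$ or $\tilde F$ misses more than $n/300$ points, then the words agree at a random $x$ with probability at most $e^{-K/300}$. Otherwise at most $n/150\leq Ms/4$ surviving pairs lie outside the graph of $y^*$. This proves the claim.

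It remains to bound the probability of~(\ref{many}). Condition on $x$, the signs and $w'$. Let $Y_t$ be the number of transpositions of $\sigma_t$ that have the form $(y_{t-1}p\ \ y^*p)$ with $p\in\tilde Z$. If~(\ref{many}) holds, then at least $s/4$ rounds mark at least $M/4$ pairs in the graph of $y^*$. One transposition accounts for at most two pairs, so in these rounds $Y_t\geq M/8\geq r$.

Given $a_1,\dots,a_{t-1}$, there are at most $\zeta n$ candidate transpositions. By~(\ref{mix}) on $X_{2r}$, any $r$ of them all occur in $\sigma_t$ with probability at most $3(2m)^rn^{-2r}$. Applying Markov's inequality to $\binom{Y_t}{r}$, we obtain
\begin{align*}
\Prob(Y_t\geq M/8\mid a_1,\dots,a_{t-1})
&\leq\left(\frac{e\zeta n}r\right)^r\frac{3(2m)^r}{n^{2r}}\left(\frac{8r}M\right)^r\\
&\leq3\left(\frac{48e}{\zeta n}\right)^r\leq n^{-0.9r}.
\end{align*}
So~(\ref{many}) has probability at most $2^sn^{-0.9rs/4}\leq n^{-rs/5}\leq e^{-h/2000}$. Since $e^{-h/2000}+e^{-h/300}<e^{-h/3000}$, this contradicts~(\ref{lower}). $\square$

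\medskip

We now pass from counting eigenvalues to a gap. The last step of the proof is the trace method of Ahlswede and Winter~\cite{AW}, which Landau and Russell~\cite{LR} used to reprove the Alon--Roichman theorem. We apply it to whole tuples instead of single elements.

\begin{proposition}
\label{end}
Let $8\leq K_1\leq n/2$, and suppose that $K\log n$ is attained on $[8,K_1]$. Then there are constants $d'$ and $\epsilon'>0$ such that a random $d'$-tuple almost surely has gap $\epsilon'$ in all irreducible representations of $G$ whose dimension $D$ satisfies $1<D\leq n^{K_1}$.
\end{proposition}

\pf{Proposition~\ref{end}}
Let $d,\epsilon,\delta$ be the constants in the hypothesis. Let $\mathcal G$ be the set of $d$-tuples $g$ with $N_K(g,\epsilon)\leq n^{-\delta K}$ for all powers of two $K\in[8,K_1]$. This set is invariant under simultaneous conjugation.

Let $\rho$ be irreducible with character $\chi$ and dimension $D$ as above, so $D\geq n-1$. Let $K$ be the largest power of two not exceeding $\max(8,\log D/(100\log n))$. Then $K\leq K_1$, $K\leq n/200$, and
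$$
\tfrac1{200}\log D\leq K\log n\leq9\log D.
$$
Put $f_0=\max(2K,n^{1-\delta/4})$. We claim that
\begin{equation}
\label{char}
|\chi(u)|\leq D^{1-\delta/10}\qquad\mbox{if }f=\fix(u)<f_0.
\end{equation}
For $f\leq n^{1-\delta/4}$ this follows from (B). Otherwise $K>8$ and $f<2K$, so $n^f\leq D^{1/50}$. By the branching rule, the restriction of $\rho$ to $\Sym(n-f)$ has at most $n^f$ irreducible constituents. As an element of this subgroup $u$ has no fixed points, so by (B) its trace in each constituent has modulus at most $D^{2/3}$. This proves~(\ref{char}).

Let $g\in\mathcal G$, let $\ell=\lceil4d\delta K\log n/\epsilon\rceil$, and let $u$ have law $\mu_g^\ell$. By~(\ref{trace}) the mean of $(\fix(u))_K/(n)_K$ is at most $2n^{-\delta K}$. Hence
$$
\Prob(\fix(u)\geq f_0)\leq2n^{-\delta K}(2n/f_0)^K\leq n^{-\delta K/2}\leq D^{-\delta/400}.
$$
Together with~(\ref{char}) this gives $\ntr\rho(\mu_g^\ell)\leq2D^{-\delta/400}$. As $\ell=O(\log D)$, it follows from~(\ref{trace}) that
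$$
N(\rho;g,\epsilon')\leq D^{-\delta'},\qquad\delta'=\delta/1000,
$$
for a constant $\epsilon'>0$ independent of $\rho$.

Put $\beta=\delta'\log D/\epsilon'$. Then $\ntr e^{-\beta\rho(\Delta_g)}\leq2D^{-\delta'}$ for $g\in\mathcal G$. By Schur's lemma, for a random $g$ the operator $\E[1_{\mathcal G}(g)e^{-\beta\rho(\Delta_g)}]$ is a scalar, and this scalar is at most $2D^{-\delta'}$.

Take $L=\lceil4/\delta'\rceil$ independent random $d$-tuples. Let $\Delta$ be the sum of their Laplacians, and let $\mathcal E$ be the event that all of them lie in $\mathcal G$. The Golden--Thompson inequality states that $\tr e^{A+B}\leq\tr e^Ae^B$ for Hermitian $A$ and $B$. Using it to split off one tuple at a time, we get
$$
\E\left[1_{\mathcal E}\,\tr e^{-\beta\rho(\Delta)}\right]\leq D\,(2D^{-\delta'})^L\leq2^LD^{-3}.
$$
So the probability that $\mathcal E$ holds and $\rho(\Delta)$ has an eigenvalue at most $\epsilon'$ is at most $2^LD^{\delta'-3}\leq2^L/D$. By (C) the sum of these bounds over $\rho$ tends to $0$. Since $\mathcal E$ holds almost surely, we can take $d'=Ld$. $\square$

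\medskip

We can now finish the proof of Theorem~\ref{main}, in two passes. We will freely lengthen tuples and decrease constants, so that finitely many almost sure properties hold at once. There are only $O(\log n)$ powers of two to consider, so the failure probabilities in Propositions~\ref{amplify} and~\ref{twocopy} can be summed over $K$.

By (A), a random pair $g$ almost surely has a gap on $X_2$. For $u$ with law $\omega$ and any $K\geq1$, inequality~(\ref{mix}) gives
$$
\E\,(\fix(u))_K/(n)_K\leq\E\,\fix(u)/n\leq2/n .
$$
As $T=O(\log n)$, it follows from~(\ref{trace}) that $N_K(g,\epsilon_1)\leq n^{-1/2}$ for all $K$ and some constant $\epsilon_1>0$. Proposition~\ref{amplify} with $h=\frac12\log n$ and $s=K$ now shows that $K\log n$ is attained on $[8,n^{1/4}]$.

For $k=\lfloor n^{1/5}\rfloor$, every nontrivial constituent of $X_k$ has dimension $1<D\leq n^k$. So by Proposition~\ref{end} a random tuple of some bounded length almost surely has a constant gap on $X_k$. This is the hypothesis of Proposition~\ref{twocopy}.

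For the second pass, put
$$
h_i(K)=\frac{K\log n}{\varphi_K^{\,1-i/3}},\qquad i=0,1,2,3.
$$
We show by induction that $h_i$ is attained on $[4^in^{1/5},n/2]$. The case $i=0$ is Proposition~\ref{twocopy}. Suppose that the statement holds for some $i\leq2$, with constant $\delta$, and let $K\geq4^{i+1}n^{1/5}$. If $n/K\leq10^6$, then $h_{i+1}(K)\leq100h_i(K)$ and there is nothing to prove. Otherwise take
$$
s=\lfloor\varphi_K^{1/3}\rfloor,\qquad h=\delta h_i(K)/16\leq\delta h_i(K/4).
$$
Then $2\leq s\leq n^{1/4}$ and $100Ks^2\leq100K(n/K)^{2/3}\leq n$. Moreover $h\geq\delta K/16\geq\log n$, and
$$
K\log n\geq hs\geq\delta h_{i+1}(K)/32\geq\delta K(\log n)^{1/3}/32\geq100K.
$$
So Proposition~\ref{amplify} applies and completes the induction step.

Since $h_3(K)=K\log n$, the two passes show that $K\log n$ is attained on $[8,n/2]$. Every irreducible representation of $G$ has dimension at most $\sqrt{n!}\leq n^{n/2}$. By Proposition~\ref{end}, there are $d$ and $\epsilon\in(0,1)$ such that a random $d$-tuple almost surely has gap $\epsilon$ in all irreducible representations of dimension greater than $1$.

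If some $g_i$ is odd, then $\Delta_g\geq4$ in the sign representation, so $g$ is $\epsilon$-expanding in $\Sym(n)$. If all $g_i$ are even, then $g$ is $\epsilon$-expanding in $\Alt(n)$, because every nontrivial irreducible representation of $\Alt(n)$ occurs in an irreducible representation of $\Sym(n)$ of dimension greater than $1$. Finally, choosing $g$ in $\Alt(n)$ amounts to conditioning on an event of fixed probability $2^{-d}$. This proves Theorem~\ref{main}. $\square$

\bigskip

\noindent
\textbf{Proof of Theorem~\ref{cubic}:}
We will store an expanding tuple of a smaller alternating group in the cycles of one permutation, in the manner of the two-generator embeddings of~\cite{NN}. By Theorem~\ref{kas} or Theorem~\ref{main}, all large alternating groups have $\epsilon_1$-expanding $L$-tuples, for some constants $L$ and $\epsilon_1>0$. Put $k=6L$, and fix distinct odd primes $q>12k$ and $p_1,\dots,p_k$.

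Let $m=\lfloor n/(q+3k)\rfloor$. Divide the $n$ points into a set $\Omega_0$, made of blocks $B_0,\dots,B_{q-1}$ of size $m$, and a remainder $\Omega_1$. For large $n$ we have $3km\leq|\Omega_1|\leq(3k+1)m$. Let $t$ be an element of order $q$ that shifts the blocks cyclically and fixes $\Omega_1$ pointwise. Put $W=B_0\cup B_1\cup B_2$.

Let $C_i\subset\Sym(W)$ be the class of elements of order $p_i$ with fewer than $p_i$ fixed points. Any $\sigma\in\Alt(W)$ is a product of elements taken from any six of these classes. Indeed, by the Frobenius formula the number of such factorizations is a positive multiple of
$$
\sum_\chi\frac{\chi(C_{i_1})\cdots\chi(C_{i_6})\chi(\sigma^{-1})}{\chi(1)^5}.
$$
The two linear characters contribute $2$. By (B) every other term has modulus at most $\chi(1)^{-1/2}$, and by (C) these terms add up to $o(1)$. So we can choose $s_i\in C_i$ such that the $L$ products $s_{6j-5}\cdots s_{6j}$ form an $\epsilon_1$-expanding tuple in $\Alt(W)$.

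Let $y$ be an involution exchanging $\Omega_1$ with a subset of $B_0\cup\dots\cup B_{3k}$ that contains $B_0,\dots,B_{3k-1}$. It fixes the other points, except possibly for one transposition inside $B_{q-1}$. We use this transposition to make $y$ even in the case of $\Alt(n)$ and odd in the case of $\Sym(n)$. Define
$$
x=t\prod_{i=1}^k y\,t^{3(i-1)}s_i\,t^{-3(i-1)}y .
$$
The $k+1$ factors have disjoint supports and distinct odd prime orders. So $x$ is even, and each factor is a power of $x$ with bounded exponent. Therefore $t$ and all the $s_i$ are words of bounded length in $x$ and $y$.

Let $v$ be a unit vector in a unitary representation, and suppose that $x$ and $y$ move it by at most $\eta$. Then $t$ and the $s_i$ move it by $O(\eta)$. So $v$ is within $O(\eta)$ of an $\Alt(W)$-invariant vector, and every element of every group $\Alt(t^iW)$ moves it by $O(\eta)$.

We now use the fact that
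$$
\Alt(A\cup B)=\Alt(A)\Alt(B)\Alt(A)\qquad\mbox{if }|B\setminus A|\leq|A\cap B|-2 .
$$
To see this, let $\pi\in\Alt(A\cup B)$. Choose $\alpha\in\Alt(A)$ taking $\pi(B\setminus A)$ into $B$, and then $\alpha'\in\Alt(B)$ such that $\alpha'\alpha\pi$ fixes $B\setminus A$ pointwise.

Applying this fact a bounded number of times to the sets $t^iW$, we see that all of $\Alt(\Omega_0)$ moves $v$ by $O(\eta)$. One more application, with $A=\Omega_0$ and $B=y\Omega_0$, gives the same for $\Alt(n)$, and hence for $\Sym(n)$ when $y$ is odd. If $\eta$ is below a suitable constant, then the average of the orbit of $v$ is a nonzero invariant vector. Thus $(x,y)$ is $\epsilon$-expanding for a constant $\epsilon>0$. $\square$

\medskip

Propositions~\ref{amplify}, \ref{twocopy} and~\ref{end} all require new generators that are independent of the old ones. Words in a single random pair are not independent in this sense, so Conjecture~\ref{conj} seems to need a further idea. Our argument also does not determine the size of the gap. In particular, it does not show that random Cayley graphs of $\Alt(n)$ are close to Ramanujan graphs.

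\end{document}
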